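\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\thesection-\Alph{subsection}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fRS}{f^{\rm RS}}
\newcommand{\one}{\mathbf{1}}

\title{\bf The Optimal Cost in Random Multi-Index Assignment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cheapest perfect matching of the complete $k$-partite $k$-uniform hypergraph with independent exponential costs. This is the random multi-index, or axial, assignment problem. For $k=2$ the optimum tends to $\zeta(2)$. For $k\ge3$ its order of magnitude is known, and in 2004 Martin, M\'ezard and Rivoire predicted the constant by the cavity method. We first prove, for every $k\ge3$, that the rescaled optimum converges and that the cavity formula bounds the limit from below. We then prove that the formula is exact for all $k$ above an absolute constant. The matching upper bound comes from a spatially coupled hypergraph. There, threshold saturation shows that a planted matching can be decoded, and a counting argument turns decodability into the existence of a cheap matching.
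\end{abstract}

The random assignment problem is one of the few disordered optimization problems whose solution by statistical physics has been fully justified. M\'ezard and Parisi~\cite{MP} predicted that the cheapest perfect matching of a complete bipartite graph with i.i.d.\ mean-one exponential costs has limiting cost $\pi^2/6$, and Aldous~\cite{Aldous} proved it. Matching $k$-tuples instead of pairs gives a much harder problem. It is NP-hard, and there are no augmenting paths with which to repair a partial solution.

Martin, M\'ezard and Rivoire~\cite{MMR1,MMR2} argued that its physics is different too. For $k\ge3$ the replica symmetric (RS) entropy reaches zero at a positive temperature. They predicted that the system freezes there, so that the optimal cost is the RS energy at that temperature.

We prove this prediction for all sufficiently large $k$. The method is the one that Barbier, Dia, Macris and Krzakala~\cite{BDMK} used for the mutual information in random linear estimation. An interpolation gives one inequality. The other is proved on a \emph{spatially coupled} system, where message passing works up to the RS threshold, and is carried back to the original system by a second interpolation. Two things must be supplied before this method applies. The matching constraints lack the convexity needed to interpolate, so we rewrite them as covering constraints. There is also no signal to decode, so we plant one, and show that decoding it proves existence in the unplanted model.

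Section~\ref{s:I} states the problem and the results. Section~\ref{s:II} reduces the theorems to six lemmas. All lemmas are proved in section~\ref{s:III}.

\section{Setting, results and earlier work}\label{s:I}

\subsection{Multi-index assignment: setting and summary}

Fix $k\ge3$ and take $k$ disjoint \emph{parts} of $n$ vertices each. An \emph{edge} consists of one vertex from each part. The $n^k$ edges have independent exponential costs $\xi_e$ with mean $n^{k-1}$. Let $L_n$ be the least total cost of $n$ disjoint edges. With costs of mean one, the optimum would be $n^{-(k-2)}\cdot L_n/n$.

Let $\nu$ be a measure on $(0,\infty)$, and let $Z$ be the sum of the points of a Poisson process of intensity $\nu$. We call $\nu$ a \emph{trial measure} if $\E Z$ and $\E Z^{-1}$ are finite. With $Z_1,\dots,Z_k$ independent copies of $Z$, the \emph{RS potential} at inverse temperature $\beta>0$ is defined by
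\begin{equation}\label{e:f}
-\beta \fRS(\beta,\nu)=\int_0^\infty\!\E\ln\Big(1+\frac{e^{-\beta\xi}}{Z_1\cdots Z_k}\Big)d\xi+k\,\E\ln Z-k\int\E\ln\Big(1+\frac rZ\Big)\nu(dr).
\end{equation}
We show that $L_n/n$ converges to a constant $c_k\ge\sup\fRS$, and that equality holds for large $k$.

Throughout, $k_0$ is a sufficiently large absolute constant, $C$ denotes absolute constants, and $o_k(1)$ tends to zero as $k\to\infty$. Entropies are in nats, and $h$ is the binary entropy function.

\subsection{Relation to earlier work}

For $k\ge3$, a first moment calculation shows that $L_n$ is at least of order $n$. Frieze and Sorkin~\cite{FS} gave an algorithm within a logarithmic factor of this for $k=3$. Frankston, Kahn, Narayanan and Park~\cite{FKNP} proved $\E L_n=\Theta(n)$ for every $k$. To our knowledge, neither the existence of the limit nor its predicted value had been established for any $k\ge3$. A planted version was studied by the cavity method in~\cite{ATSZ}. Hierarchical M\'ezard--Parisi formulas have recently been obtained for diluted spin glasses and random $K$-SAT~\cite{OAI,Pan}. They concern other models, and they optimize over arbitrarily many levels of replica symmetry breaking.

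Our interpolations descend from those of Guerra~\cite{Guerra}, Franz and Leone~\cite{FL}, and Panchenko and Talagrand~\cite{PT}. Fixed degrees are handled with a reserve of unused half-edges, as in Montanari~\cite{Mon} and Bayati, Gamarnik and Tetali~\cite{BGT}.

Threshold saturation was established by Kudekar, Richardson and Urbanke~\cite{KRU}. Our proof of it is a version of the potential arguments of~\cite{KYMP,KRUwave}. Besides~\cite{BDMK}, spatial coupling has served as a proof technique for codes~\cite{GMU} and for lower bounds on satisfiability thresholds~\cite{AHMU}.

Our state evolution is the recursion for reconstruction on trees, whose link with glass transitions is due to M\'ezard and Montanari~\cite{MM}. Planted models were used to study unplanted ones in~\cite{AC,CKPZ}. Counting conditionally on local neighborhoods follows~\cite{BC,DSS}. Boosting an exponentially small probability by concentration goes back to Frieze~\cite{Frieze}.

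\subsection{The cavity equation}

The local limit of the problem is the \emph{Poisson tree}. Its root belongs to infinitely many edges, whose costs form a Poisson process of rate one on $(0,\infty)$. Each of these edges has $k-1$ further vertices, which are roots of independent copies of the tree.

We write $\int\E[\,\cdot\,]\,d\xi$ for the integral over an edge of cost $\xi$ with independent Poisson trees attached to its $k$ vertices. Mecke's formula for Poisson processes then reads
$\E\sum_{e\ni{\rm root}}\varphi(e)=\int\E\,\varphi\,d\xi$.

The cavity equation is
\begin{equation}\label{e:cav}
Z_{v\to e}=\sum_{g\ni v,\ g\ne e}r_{g\to v},\qquad r_{g\to v}=e^{-\beta\xi_g}\prod_{v'\in g\setminus v}Z_{v'\to g}^{-1}.
\end{equation}
By a \emph{solution} we mean one in which $Z_{v\to e}\in(0,\infty)$ is a measurable function of the subtree left at $v$ when $e$ is removed. The numbers $r_{g\to{\rm root}}$ then form a Poisson process, whose intensity we call $\nu_\beta$. Put $Z_v=\sum_{g\ni v}r_{g\to v}$ and
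\begin{equation}\label{e:x}
\omega_e=e^{-\beta\xi_e}\prod_{v\in e}Z_{v\to e}^{-1},\qquad x_e=\frac{\omega_e}{1+\omega_e}=\frac{r_{e\to v}}{Z_v}\quad(v\in e).
\end{equation}
Thus $\sum_{e\ni v}x_e=1$ at every vertex. The RS energy and entropy are
\[
u(\beta)=\int\xi\,\E x\,d\xi,\qquad s(\beta)=\int\E\big[-x\ln x+(k-1)(1-x)\ln(1-x)\big]d\xi .
\]

\begin{lemma}[RS solution]\label{l:rs}
Let $k\ge k_0$ and $\mathcal I=[e^{1-k},e^{3-k}]$. For $\beta\in\mathcal I$, iterating \eqref{e:cav} from a constant, with a rescaling at each step, gives a solution. For this solution $\nu_\beta$ is a trial measure, $u$ and $s$ are continuous, and, uniformly on $\mathcal I$,
\[
\fRS(\beta,\nu_\beta)=u(\beta)-s(\beta)/\beta,\qquad \beta u(\beta)=1+o_k(1),\qquad s(\beta)=\ln(1/\beta)+2-k+o_k(1).
\]
\end{lemma}

We use this solution from now on. Its entropy is positive at the left end of $\mathcal I$ and negative at the right end.

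\begin{definition}[Freezing point]
$\beta_s$ is the largest zero of $s$ in $\mathcal I$.
\end{definition}

\subsection{Results: existence and value of the limit}

\begin{thm}[Limit and lower bound]\label{t:1}
For every $k\ge3$ there is a finite constant $c_k$ such that $L_n/n\to c_k$ in $L^1$. For every $\beta>0$ and every trial measure $\nu$,
\[
c_k\ge\fRS(\beta,\nu).
\]
\end{thm}

\begin{thm}[Formula for the optimal cost]\label{t:2}
For every $k\ge k_0$,
\[
c_k=\max_{\beta,\nu}\fRS(\beta,\nu)=u(\beta_s).
\]
In particular, $c_k=(1+o_k(1))e^{k-2}$.
\end{thm}

\subsection{The freezing scenario}

Theorem~\ref{t:2} is the prediction of~\cite{MMR1,MMR2}, and it is an exact identity for each fixed $k\ge k_0$. In their picture, good matchings are isolated points, with no phase of extended clusters in between. Lemma~\ref{l:gap} below is the form of this picture that we need. That lemma and lemma~\ref{l:rs} are where large $k$ is essential. We have not computed $k_0$, and we do not prove the equality for $3\le k<k_0$.

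\section{Strategy of the proof}\label{s:II}

\subsection{From matchings to covers}

It is convenient to generate edges as a Poisson process of intensity $n\,d\xi$. Each edge has $k$ \emph{sockets}, one per part, and each socket is attached to a uniform vertex of its part. The cheapest copies of the $n^k$ tuples have independent exponential costs of mean $n^{k-1}$, so the law of $L_n$ is unchanged. We call this the \emph{homogeneous ensemble}.

For $\theta>0$ and a finite set $F$ of edges, let
\begin{equation}\label{e:H}
\begin{aligned}
\cH(F)&=\sum_{e\in F}\xi_e+\theta\sum_v|\deg_F(v)-1|\\
&=\sum_{e\in F}(\xi_e+k\theta)+\sum_v\big(2\theta\,\one\{F\text{ does not cover }v\}-\theta\big).
\end{aligned}
\end{equation}
In the second form a vertex asks only to be covered, and this is the source of convexity. Put $C_\theta=\min_F\cH(F)$, so that $C_\theta\le L_n$.

Only edges of cost at most $k\theta$ matter for $C_\theta$. Their number is Poisson with mean $k\theta n$, and adding one changes $C_\theta$ by at most $k\theta$. The bounded differences inequality and the Poisson tail bound give a constant $K=K(k,\theta)$ with
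\begin{equation}\label{e:conc}
\PP(|C_\theta-\E C_\theta|\ge tn)\le Ke^{-t^2n/K},\qquad0\le t\le1 .
\end{equation}

\subsection{Block ensembles and two interpolations}

Let $J$ be a doubly stochastic $\Gamma\times\Gamma$ matrix, and let $n=\Gamma N$. In the \emph{$J$-ensemble}, every part has $N$ vertices at each of $\Gamma$ positions. Edges at position $i$ arrive with intensity $N\,d\xi$. Each of their sockets independently chooses position $j$ with probability $J_{ij}$, and then a uniform vertex there. The bound \eqref{e:conc} holds in this ensemble with the same $K$.

\begin{lemma}[Comparison of ensembles]\label{l:comp}
For fixed $k,\theta,J$, we have $\E^{\rm hom}C_\theta\le\E^JC_\theta+O(n^{2/3})$. Moreover, $c(\theta)=\lim_n\E^{\rm hom}C_\theta/n$ exists.
\end{lemma}

The function $c(\theta)$ is nondecreasing. We define $c_k=\sup_\theta c(\theta)$.

\begin{lemma}[Completion]\label{l:compl}
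The constant $c_k$ is finite, and $\limsup_n\E L_n/n\le c_k$.
\end{lemma}

\begin{lemma}[RS bound]\label{l:guerra}
$c_k\ge\fRS(\beta,\nu)$ for every $\beta>0$ and every trial measure $\nu$.
\end{lemma}

These three lemmas prove theorem~\ref{t:1}. Indeed,
\[
\E|L_n/n-c_k|\le\E(L_n-C_\theta)/n+\E|C_\theta/n-c_k|.
\]
By \eqref{e:conc}, the upper limit of the right side is at most $2(c_k-c(\theta))$, and $\theta$ is arbitrary.

\subsection{A planted matching and its state evolution}\label{s:se}

Let $k\ge k_0$ and $\beta\in\mathcal I$. Given the Poisson tree, we generate a random perfect matching with indicators $\sigma_e$, working outwards from the root.
\begin{itemize}
\item The root selects the edge $e$ with probability $x_e$.
\item Suppose $v$ is reached through $e$. If $\sigma_e=1$, all other edges at $v$ get $\sigma=0$. If $\sigma_e=0$, then $v$ selects $g\ne e$ with probability
\begin{equation}\label{e:pi}
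\pi_g=\frac{x_g}{1-x_e}=\frac{r_{g\to v}}{Z_{v\to e}} .
\end{equation}
\end{itemize}
Then $\sigma_e=1$ with probability $x_e$. The weights $\pi_g$ depend only on the subtree at $v$.

A \emph{vertex message} $\B$ assigns a binary-input channel, measurably, to every subtree hanging from a vertex. Its input is the value of $\sigma$ on the parent edge. An \emph{edge message} $\A$ does the same for subtrees consisting of an edge $g$ and $k-1$ vertex subtrees, with input $\sigma_g$. Channels with the same law of posteriors are identified. A message is \emph{trivial} if its output is independent of its input, and \emph{perfect} if its output determines its input. In a mixture of messages, the output reveals which one was used.

State evolution consists of two operators.
\begin{itemize}
\item The edge message $\cE\B$ sends its input independently through the channels $\B$ of the $k-1$ vertex subtrees.
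\item The vertex message $\cV\A$ generates $\sigma$ on the child edges by the rule above, and sends these values independently through the channels $\A$.
\end{itemize}
A \emph{fixed point} is a pair with $\A=\cE\B$ and $\B=\cV\A$.

All the following entropies are conditional on the tree. Let $\Phi(\A)$ be the mean entropy of the root's selection given the outputs of $\A$ on all its edges. Split an edge into one of its vertex subtrees and the remaining edge subtree, and put
\[
[\A,\B]=\int\E\,H(\sigma_e\mid\text{outputs of $\A$ and $\B$})\,d\xi .
\]
This is bilinear under mixtures, and we extend it to differences. Both $\Phi$ and $[\cdot,\cdot]$ are bounded by $\int\E h(x)\,d\xi<\infty$. The \emph{Bethe entropy} of a fixed point is
\[
\cS(\A,\B)=k\Phi(\A)-(k-1)[\A,\B].
\]
For the trivial fixed point it equals $s(\beta)$, and for the perfect one it is zero.

\begin{lemma}[Entropy gap]\label{l:gap}
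For $k\ge k_0$ and $\beta\in\mathcal I$, every nontrivial fixed point satisfies
\[
\cS(\A,\B)\le-\frac{\sqrt\beta}{400}\,[\A,\B].
\]
\end{lemma}

\subsection{Proof of $c_k=u(\beta_s)$ by spatial coupling}

\noindent\textbf{The coupled ensemble.}
Take positions in $\mathbb Z/\Gamma\mathbb Z$, with $\Gamma\ge2w$. Let $J_{ij}=1/w$ for $j-i\in\{0,\dots,w-1\}$, and $J_{ij}=0$ otherwise. The edges at the $w$ positions $-w+1,\dots,0$ form the \emph{seed}. The local limit is the Poisson tree, with an independent uniform offset $j-i$ on each incidence between an edge and a vertex. The offsets are independent of the costs, so $x$ and $\sigma$ are defined as before.

\medskip\noindent\textbf{Decoding from the seed.}
Once the RS entropy is negative, the seed determines the entire matching.

\begin{lemma}[Threshold saturation]\label{l:sat}
Let $k\ge k_0$, $\beta\in\mathcal I$ and $s(\beta)<0$. There is $w$ such that, for every $\Gamma\ge2w$, the matching $\sigma$ is almost surely determined by the tree, the positions, and the values of $\sigma$ on the seed.
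\end{lemma}

\noindent\textbf{From decoding to existence.}
Conditionally on typical local neighborhoods, the expected number of matchings that look like $\sigma$ is about $e^{ns(\beta)}$. Decodability shows that these matchings are spread over about as many hypergraphs as possible.

\begin{lemma}[Counting]\label{l:count}
Under the assumptions of lemma~\ref{l:sat}, for all $\theta,\eta>0$ there is a coupled ensemble in which, for all large $N$,
\[
\PP\big(C_\theta\le(u(\beta)+\eta)n\big)\ge e^{(s(\beta)-\eta)n}.
\]
\end{lemma}

\noindent\textbf{Closing the chain.}
Fix $\theta$. Take $\beta$ slightly above $\beta_s$ and $\eta$ small. Lemma~\ref{l:count} and \eqref{e:conc} bound $\E C_\theta$ in the coupled ensemble, and lemma~\ref{l:comp} transfers the bound:
\[
c(\theta)\le u(\beta)+\eta+\sqrt{K(|s(\beta)|+\eta)} .
\]
The constant $K$ does not depend on $w$ or $\Gamma$. Letting $\eta\to0$ and $\beta\downarrow\beta_s$ gives $c(\theta)\le u(\beta_s)$. With lemmas~\ref{l:rs} and~\ref{l:guerra},
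\[
u(\beta_s)=\fRS(\beta_s,\nu_{\beta_s})\le\sup_{\beta,\nu}\fRS(\beta,\nu)\le c_k=\sup_\theta c(\theta)\le u(\beta_s).
\]
Lemma~\ref{l:rs} also gives $\beta_s=(1+o_k(1))e^{2-k}$. This proves theorem~\ref{t:2}.

\section{Proofs}\label{s:III}

\subsection{Comparison of ensembles: lemma~\ref{l:comp}}\label{s:comp}

Keep only edges of cost at most $k\theta$. We allow sockets to be \emph{free}, meaning unattached, and define $\cH$ by the second line of \eqref{e:H}. Moving one socket, or adding an isolated vertex, changes every $\cH(F)$ by $O(1)$.

Let $\delta=n^{-1/3}$ and $t\in[0,1]$. In each part, create ${\rm Po}(tN)$ vertices at each position and ${\rm Po}((1-t)n)$ \emph{global} vertices. Given these numbers, sockets act independently. A socket at position $i$ attaches to any given vertex at position $j$ with probability $(1-\delta)J_{ij}/N$. It attaches to any given global vertex with probability $(1-\delta)/n$. It is free with the remaining probability $\phi_i$, which also depends on the part.

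Outside an event of probability $e^{-\Omega(n^{1/3})}$, all $\phi_i$ are at least $\delta/2$. On that event we set $C_\theta=0$, which changes the expectations and derivatives below by $o(1)$. At $t=0$ and $t=1$ the model can be coupled with the homogeneous ensemble and the $J$-ensemble, respectively, by changing $O(\delta n)$ sockets and vertices in expectation.

By the formula for the derivative of a Poisson expectation,
\begin{equation}\label{e:der}
\frac d{dt}\E C_\theta=n\sum_{\rm parts}\E\Big[\frac1\Gamma\sum_j\Delta_j-\Delta_{\rm gl}\Big]+o(1),
\end{equation}
where $\Delta_j$ and $\Delta_{\rm gl}$ are the increments caused by one additional vertex of the given kind. An additional vertex at $j$ captures each free socket at $i$ independently, with probability
\[
p_j(i)=\frac{(1-\delta)J_{ij}}{N\phi_i}=O(n^{-2/3}).
\]
For a global vertex the probability is $\Gamma^{-1}\sum_jp_j(i)$.

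Condition on the system before the addition. Let $U_a$ be the set of free sockets, in the part under consideration, whose edge lies in some $F$ with $\cH(F)\le C_\theta+a$. By \eqref{e:H}, the increment is
\[
-\theta+\int_0^{2\theta}\one\{\text{no socket of $U_a$ is captured}\}\,da .
\]
For capture probabilities $p$, the event in the integral has probability
\[
\prod_{U_a}(1-p)=\exp\Big(-\sum_{U_a}p\Big)+O(\max p).
\]
The exponential is convex in $p$. By Jensen's inequality, \eqref{e:der} is at least $-O(n^{1/3})$. Integrating in $t$ proves the comparison.

Now write $a_n=\E^{\rm hom}C_\theta$. Taking $J$ to be the identity gives $a_{\Gamma n}\le\Gamma a_n+O(n^{2/3})$ for $\Gamma=2,3$. Hence $a_m/m\le a_n/n+O(n^{-1/3})$, uniformly over $m=2^i3^jn$. The ratio of consecutive numbers of this form tends to one. Also $|a_{m+1}-a_m|=O(1)$, by the obvious coupling. Therefore $\limsup a_m/m\le\liminf a_n/n$. \qed

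\subsection{The RS bound by interpolation: lemma~\ref{l:guerra}}

Fix $\theta$ and put $\varepsilon=e^{-\beta\theta}$. Let $r_1,r_2,\dots$ be a Poisson process of intensity $\nu$, with sum $Z$, and set
\[
Q=1-(1-\varepsilon^2)\prod_a(1+\varepsilon r_a)^{-1}\in[\varepsilon^2,1].
\]
For $\ell\ge1$ define
\[
\gamma_\ell=\frac{(1-\varepsilon^2)^\ell}{\ell},\qquad\lambda_\ell=\int\big(1-(1+\varepsilon r)^{-\ell}\big)\nu(dr).
\]
Then $\E(1-Q)^\ell/\ell=\gamma_\ell e^{-\lambda_\ell}$.

We keep the conventions of section~\ref{s:comp}. At time $t$, each part now has ${\rm Po}(tn)$ global vertices and no others. A socket attaches to any given vertex with probability $(1-\delta)/n$. With probability $(1-\delta)(1-t)$ it receives a \emph{field}, which is an independent copy of $Q$. It is free with the remaining probability $\phi$. Let
\[
\mathcal Z_t=\sum_Fe^{-\beta\cH(F)}\prod_{\text{fields on sockets of }F}Q^{-1},
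\]
and let $\langle\cdot\rangle$ denote the average over independent samples $F_1,F_2,\dots$ of this Gibbs measure. At the endpoints,
\[
\E\ln\mathcal Z_1\ge-\beta c(\theta)n-o(n),\qquad
\E\ln\mathcal Z_0=n\int_0^{k\theta}\E\ln\Big(1+\frac{\varepsilon^ke^{-\beta\xi}}{Q_1\cdots Q_k}\Big)d\xi+o(n).
\]

Consider one part and put $p=(1-\delta)/(n\phi)$. Let $\alpha_\ell$ be $p$ times the number of its free sockets whose edge lies in $F_1\cup\dots\cup F_\ell$. Increasing $t$ adds vertices at rate $n$. Expanding the logarithm, each one changes $\ln\mathcal Z_t$ on average by
\[
\ln\frac1\varepsilon+\E\ln\big(1-(1-\varepsilon^2)\langle\one\{\text{it is not covered}\}\rangle\big)
=\ln\frac1\varepsilon-\sum_\ell\gamma_\ell\,\E\langle e^{-\alpha_\ell}\rangle+o(1).
\]
Decreasing $t$ gives a field to each free socket at rate $np$. A new field on the edge $e$ changes $\ln\mathcal Z_t$ by
\[
\ln\big(1-(1-Q)\langle\one\{e\notin F\}\rangle\big)-\ln Q=\sum_\ell\frac{(1-Q)^\ell}\ell\big(1-\langle\one\{e\notin F\}\rangle^\ell\big).
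\]
The contribution of this part to $n^{-1}\frac d{dt}\E\ln\mathcal Z_t$ is therefore, up to $o(1)$,
\[
\ln\frac1\varepsilon-\sum_\ell\gamma_\ell\,\E\big\langle e^{-\alpha_\ell}+\alpha_\ell e^{-\lambda_\ell}\big\rangle
\le\ln\frac1\varepsilon-\sum_\ell\gamma_\ell(1+\lambda_\ell)e^{-\lambda_\ell}.
\]
We used the convexity inequality $e^{-\alpha}\ge e^{-\lambda}(1+\lambda-\alpha)$. The last series can be summed:
\[
\sum_\ell\gamma_\ell e^{-\lambda_\ell}=-\E\ln Q,\qquad
\sum_\ell\gamma_\ell\lambda_\ell e^{-\lambda_\ell}=\int\big(\E\ln(1+\varepsilon r/Q)-\ln(1+\varepsilon r)\big)\nu(dr).
\]

Integrate in $t$. It follows that $-\beta c(\theta)$ is at most $k\varepsilon\,\E Z$ plus the right side of \eqref{e:f} with $Z$ replaced by $Q/\varepsilon$. As $\theta\to\infty$ we have $Q/\varepsilon\to Z$, while $Q/\varepsilon\le Z+1$ and $\varepsilon/Q\le Z^{-1}+1$. Dominated convergence finishes the proof. \qed

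\subsection{Completing an almost perfect matching: lemma~\ref{l:compl}}

A family of sets, with repetitions allowed, is \emph{$\varkappa$-spread} if a uniform member contains any given set $S$ with probability at most $\varkappa^{-|S|}$. We use the following theorem of~\cite[Theorem~1.7]{FKNP}. There is an absolute constant $K_0$ such that, for every $\varkappa$-spread family of sets of size at most $\ell$, the least total weight of a member has expectation at most $K_0\ell/\varkappa$. The weights are i.i.d.\ uniform on $[0,1]$ or, as noted there, exponential with mean one.

Perfect matchings are $(n/e)^{k-1}$-spread. Hence $\E L_n\le K_0e^{k-1}n$, and $c_k<\infty$.

Fix small $\varepsilon,\delta>0$. Write $\xi_e=\min\{\xi'_e/(1-\varepsilon),\,\xi''_e/\varepsilon\}$, where $\xi'$ and $\xi''$ are independent copies of the cost array. Put $m=\lfloor\delta n\rfloor$ and $n'=n-(k-1)m$. Consider sets $R$ with $(k-1)m$ vertices in each part. Call $R$ \emph{good} if its complement contains a matching with $n'-m$ edges and $\xi'$-cost at most $(c_k+\delta)n'(n/n')^{k-1}$.

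Each $R$ is good with probability $1-o(1)$. To see this, take a minimizer of $\cH$ for the rescaled problem on the complement, with $\theta=4(c_k+1)/\delta$. With high probability $C_\theta\le(c_k+\delta)n'$. Delete all its edges that meet a vertex of degree at least two. What remains is a matching that misses at most $2C_\theta/\theta\le m$ vertices in each part. By Markov's inequality, with probability $1-o(1)$ at least half of all sets $R$ are good. Fix such a $\xi'$.

A \emph{stub} is a $(k-1)$-tuple that has a vertex in every part but one. For each part choose a list of $m$ stubs missing that part, with all $km$ stubs disjoint. Make this choice uniformly, conditionally on the union $R$ being good. Fix a witnessing matching for each good $R$. It leaves $m$ further vertices in each part. Assign these by a uniform bijection to the stubs missing that part. This gives $km$ edges, which complete the witness to a perfect matching.

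These completions form a spread family, however the leftover vertices depend on $R$. Let $S$ be a set of $a\ge1$ edges.
\begin{itemize}
\item There are $k^a$ ways to specify a stub inside each edge of $S$.
\item Before conditioning, these stubs are all chosen with probability at most $(m/n'^{\,k-1})^a$. Conditioning costs a factor of at most two.
\item Given the stubs, the prescribed vertices are assigned to them with probability at most $(e/m)^a$.
\end{itemize}
So we may take $\varkappa=n'^{\,k-1}/(2ek)$. Apply the theorem to the costs $\xi''$. For the exceptional $\xi'$, use instead the optimal perfect matching for $\xi''$, which contributes $o(n)$ to the expectation. We obtain
\[
\limsup_n\frac{\E L_n}n\le(1-k\delta)^{1-k}\Big(\frac{c_k+\delta}{1-\varepsilon}+\frac{2eK_0k^2\delta}\varepsilon\Big).
\]
Let $\delta\to0$, and then $\varepsilon\to0$. \qed

\subsection{The RS solution: lemma~\ref{l:rs}}\label{s:rs}

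\noindent\textbf{Two estimates for Poisson sums.}
Let $(\xi_g)$ be a Poisson process of rate one, with i.i.d.\ nonnegative integrable marks $(W_g,W'_g)$. Put
\begin{equation}\label{e:Y}
Y=\beta\sum_ge^{-\beta\xi_g}W_g,\qquad Y'=\beta\sum_ge^{-\beta\xi_g}W'_g .
\end{equation}
Then $\E Y=\E W$ and ${\rm Var}\,Y=\beta\,\E W^2/2$. Call $Y$ \emph{regular} if $\PP(|Y-1|>\varepsilon_0)\le\varepsilon_0$, where $\varepsilon_0$ is a small absolute constant. Split the points by fair coins, so that $Y=Y_1+Y_2$ and $Y'=Y_1'+Y_2'$ with independent halves. We claim that
\begin{equation}\label{e:neg}
\E Y^{-8}\le\E Y_1^{-8}\le C\qquad\text{if $Y$ is regular.}
\end{equation}

Let $\Lambda(z)=-\ln\E e^{-zY}$. The function $z\Lambda'(z)=\beta^{-1}\E(1-e^{-z\beta W})$ is nondecreasing. For small $\varepsilon_0$, regularity gives $\Lambda(100)-\Lambda(50)\ge48$. Hence $z\Lambda'(z)\ge48$ for $z\ge100$, and there
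\[
\E e^{-zY_1}=e^{-\Lambda(z)/2}\le(z/100)^{-24}.
\]
Now \eqref{e:neg} follows from $7!\,\E Y_1^{-8}=\int_0^\infty z^7\,\E e^{-zY_1}dz$.

Next, suppose that $Y,Y'$ are regular and $\E W=\E W'$. For $a,b\ge0$ with $a+b=4$,
\begin{equation}\label{e:split}
\E\frac{(Y-Y')^2}{Y^aY'^{\,b}}\le4\,\E(Y_1-Y_1')^2\;\E\frac1{Y_2^aY_2'^{\,b}}\le C\beta\,\E(W-W')^2 .
\end{equation}
Here we bounded $(Y-Y')^2$ by twice the sum of the squares of its two halves. In each term we kept only the other half in the denominator.

\medskip\noindent\textbf{The iteration.}
Start with $M=1$ at every vertex. Given the current values, set $W_g=\prod_{v'\in g\setminus v}M_{v'}$ for the child edges $g$ of $v$. Define $Y$ by \eqref{e:Y}, and take as the new value at $v$
\begin{equation}\label{e:M}
M=\frac1{\kappa Y},\qquad\kappa=\E Y^{-1}.
\end{equation}
Thus $\E M=\E Y=1$ and $\kappa\ge1$ at every step.

Suppose that $\E M^2\le1+1/k$. Then ${\rm Var}\,Y\le2\beta$, so $Y$ is regular. By Cauchy--Schwarz and \eqref{e:neg}, $\E(Y^{-1}-1)^2\le C\sqrt\beta$. The new values therefore satisfy
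\begin{equation}\label{e:mom}
\kappa=1+o_k(1),\qquad\E M^2\le1+C\sqrt\beta\le1+1/k,
\end{equation}
and these bounds hold at all steps.

For two iterates $M,M'$, telescoping the product gives $\E(W-W')^2\le Ck^2\E(M-M')^2$. By \eqref{e:split} with $a=b=2$, one step multiplies $\E(M-M')^2$ by at most $Ck^2\beta\le1/4$. So the iterates converge in $L^2$, uniformly on $\mathcal I$. The limit is a function of the subtree and satisfies \eqref{e:M} and \eqref{e:mom}. Then $Z=(\kappa^{k-1}/\beta)^{1/k}\,Y$ solves \eqref{e:cav}, $\nu_\beta$ is a trial measure, and
\begin{equation}\label{e:omega}
\omega=\kappa\beta e^{-\beta\xi}M_1\cdots M_k .
\end{equation}

By induction and \eqref{e:neg}, every iterate is continuous in $\beta$ as an element of $L^2$. The same holds for the limit. The integrands in $u$ and $s$ are bounded in absolute value by $\xi\omega$ and $Ck\sqrt\omega$. Hence $u$ and $s$ are continuous, by uniform integrability.

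\medskip\noindent\textbf{The identities.}
Since $Z_{v\to e}=(1-x_e)Z_v$, equation \eqref{e:x} gives
\[
-\ln x_e=\beta\xi_e+\sum_{v\in e}\ln Z_v+(k-1)\ln(1-x_e).
\]
Multiply by $x_e$ and integrate. Mecke's formula gives $\int\E[x_e\ln Z_v]\,d\xi=\E\ln Z$, so
\[
s-\beta u=k\,\E\ln Z-(k-1)\int\E\ln(1+\omega)\,d\xi=-\beta\fRS(\beta,\nu_\beta).
\]

Finally, $\int\E[x\,\cdot\,]\,d\xi$ is a probability measure. By \eqref{e:mom}, $\kappa M_1\cdots M_k\to1$ in $L^2$ as $k\to\infty$. By \eqref{e:omega}, under this measure $\beta\xi$ has mean $1+o_k(1)$, $-\ln x$ has mean $\ln(1/\beta)+1+o_k(1)$, and $x$ has mean $O(\beta)$. Since $1-x\le-(1-x)\ln(1-x)/x\le1$, the asymptotics of $u$ and $s$ follow. \qed

\subsection{Fixed points of state evolution: lemma~\ref{l:gap}}

For a vertex subtree, let $P_0,P_1$ be the output laws of $\B$. Let $R$ be the density of the absolutely continuous part of $P_0$ with respect to $P_1$. Let $D$ be the corresponding density of $P_1$ with respect to $P_0$. In expectations, $R$ is always sampled under $P_1$, and $D$ under $P_0$. Put
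\[
b=\int\sqrt{dP_0\,dP_1},\qquad m=\int\min(dP_0,dP_1),\qquad\bar b=\E[\sqrt M\,b]\le1 .
\]
Given the subtree, $b$ and $m$ are the means of $\sqrt R$ and $\min(R,1)$. By Cauchy--Schwarz, $b^2\le2m$. Let $\varepsilon_1>0$ be a small absolute constant.

\medskip\noindent\textbf{If $\bar b>1-\varepsilon_1$, the fixed point is trivial.}
On input $1$ all child edges have $\sigma=0$. The fixed point equation thus gives
\[
R=\sum_g\pi_g\prod_{v'\in g\setminus v}D_{v'} .
\]
Hence $Y'=YR$ has the form \eqref{e:Y}, with marks $W'_g=\prod_{v'}M_{v'}D_{v'}$.

We have $\E(\sqrt R-1)^2\le2(1-\E b)\le2\varepsilon_1+o_k(1)$. So $Y$ and $Y'$ are close to one in probability, and both are regular if $\varepsilon_1$ is small and $k$ is large. The uniform integrability given by \eqref{e:neg} lets us also assume $\E(YY')^{-1}\le3/2$.

In particular $R>0$ almost surely, that is, $P_1\ll P_0$. Thus $D$ has conditional mean one, and then so does $R$. Put $X=\E(MD-M)^2$. Then
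\[
\E M^2+X=\E\frac{M^2}R=\frac1{\kappa^2}\E\frac1{YY'}\le\frac32,
\]
and consequently
\[
\E(W'-W)^2=(\E M^2+X)^{k-1}-(\E M^2)^{k-1}\le k(3/2)^kX .
\]
Since $\E W'=\E W=1$, estimate \eqref{e:split} gives
\[
X=\E\frac{M^2(R-1)^2}R=\frac1{\kappa^2}\E\frac{(Y'-Y)^2}{Y^3Y'}\le C\beta k(3/2)^kX .
\]
As $\beta\le e^{3-k}$, this forces $X=0$. So $P_0=P_1$ almost surely.

\medskip\noindent\textbf{If $\bar b\le1-\varepsilon_1$, the stated inequality holds.}
Let $y$ be the posterior probability of $\sigma_e=1$ given the outputs of $\B$ at the $k$ vertices of $e$. At a fixed point, the posterior of the root's selection assigns such a probability to each of its edges. Therefore
\[
\Phi(\A)=\int\E[-y\ln y]\,d\xi,\qquad[\A,\B]=\int\E h(y)\,d\xi .
\]
Given $\sigma_e=1$, we have $(1-y)/y=\rho/\omega$, where $\rho=R_1\cdots R_k$. Changing measure to $\sigma_e=1$ yields
\[
\cS=\int\E\big[x\,\psi(\rho/\omega)\big]d\xi,\qquad\psi(t)=\ln(1+t)-(k-1)\,t\ln(1+1/t).
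\]

For large $k$ we have
\[
\psi(t)\le-\min(t,1)+\sqrt{te^{3-k}} .
\]
For $t\le k$, this follows from $\ln(1+t)\le\min(t,1)\ln(1+k)$ and $t\ln(1+1/t)\ge\min(t,1)\ln2$. For $t\ge k$, the bound $t\ln(1+1/t)\ge1-1/(2t)$ gives $\psi(t)\le\ln(te^{3-k})-1$, and $\ln z\le\sqrt z$.

By $x\le\omega$ and \eqref{e:omega}, the square root term contributes at most
\[
e^{(3-k)/2}\int\E\sqrt{\omega\rho}\,d\xi=2\sqrt{\kappa e^{3-k}/\beta}\;\bar b^{\,k}\le6\bar b^{\,k}.
\]
Hence
\begin{equation}\label{e:S}
\cS\le6\bar b^{\,k}-\int\E\frac{\min(\omega,\rho)}{1+\omega}\,d\xi .
\end{equation}

We bound the last integral from below by separating the $k$-th vertex. Write $M=M_k$, $\omega=\omega'M$, $\rho=\rho'R_k$ and $M^*=\max(M,1/M)$. Set
\[
I=\int\E\frac{\min(\omega',\rho')}{1+\omega'}\,d\xi .
\]
Replacing $\omega'$ by $\omega$ changes this integrand by a factor between $1/M^*$ and $M^*$. Also $\E[MM^*]\le1+\E M^2\le3$. Since $\min(\omega,\rho)\ge\min(\omega,\rho')\min(1,R_k)$, the integral in \eqref{e:S} is at least $I\,\E[m/M^*]$. By Cauchy--Schwarz,
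\begin{equation}\label{e:cs}
\bar b^{\,2}\le\E[MM^*]\,\E[b^2/M^*]\le6\,\E[m/M^*].
\end{equation}

To bound $I$, we use the fixed point equation again. It says that $P_0=\sum_g\pi_gP^{(g)}$, where $P^{(g)}$ differs from $P_1$ only in that $g$ has input $1$. So
\[
m\le\sum_g\int\min(dP_1,\pi_g\,dP^{(g)})=\sum_g\E\big[\min(\pi_g,\rho'_g)\mid\text{tree}\big],
\]
where $\rho_g'$ is the product of the variables $R$ at the $k-1$ child vertices of $g$. Multiply by $M$ and apply Mecke's formula. Adding the edge $g$ to a vertex changes its value $M$ to $M/(1+\omega)$, and gives $\pi_g=x\le\omega$. Thus
\[
\frac{\bar b^{\,2}}2\le\E[Mm]\le\int\E\Big[M\,\frac{\min(\omega,\rho')}{1+\omega}\Big]d\xi\le3I .
\]
Together with \eqref{e:S} and \eqref{e:cs}, this gives, for large $k$,
\[
\cS\le6\bar b^{\,k}-\bar b^{\,4}/36\le-\bar b^{\,4}/72 .
\]

On the other hand, $h(y)\le2\sqrt{y(1-y)}$ gives
\[
[\A,\B]\le2\int\E\big[\sqrt{x(1-x)}\,b_1\cdots b_k\big]d\xi\le4\sqrt{\kappa/\beta}\;\bar b^{\,k}\le5\bar b^{\,4}/\sqrt\beta .
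\]
The last two displays prove the lemma. \qed

\subsection{Threshold saturation: lemma~\ref{l:sat}}

\noindent\textbf{Properties of the entropies.}
Write $\A'\preceq\A$ if every channel of $\A'$ is a degradation of the corresponding channel of $\A$. Mixtures, $\cE$ and $\cV$ preserve this order. We have
\begin{equation}\label{e:pos}
[\A'-\A,\B'-\B]\ge0\qquad\text{if }\A'\preceq\A,\ \B'\preceq\B .
\end{equation}
Indeed, denoting outputs by the same letters, the left side is $I(\sigma;\A\mid\A',\B')-I(\sigma;\A\mid\A',\B)$. The two sides of the edge are independent given $\sigma$, so this equals $I(\A;\B\mid\A')-I(\A;\B'\mid\A')$. It is nonnegative by data processing.

Let $\A^t=(1-t)\A+t\A'$ and $\B^t=(1-t)\B+t\B'$, and put $\Psi(\B)=[\cE\B,\B]/k$. Then
\begin{equation}\label{e:diff}
\frac d{dt}\Phi(\A^t)=[\A'-\A,\cV\A^t],\qquad\frac d{dt}\Psi(\B^t)=[\cE\B^t,\B'-\B].
\end{equation}
The second identity holds because $[\cE\B,\B]$ is a symmetric $k$-linear form in $\B$.

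For the first, differentiate in the channel of one edge $g$ at a time. The entropy of the root's selection is the entropy of $\sigma_g$, plus the entropy of the selection given $\sigma_g$. The latter does not depend on the channel of $g$. So $g$ contributes the change in the conditional entropy of $\sigma_g$. This is at most $h(x_g)$ in absolute value, which is summable. Mecke's formula now gives \eqref{e:diff}.

\medskip\noindent\textbf{The half-line.}
Let positions range over $\mathbb Z$. Observe all offsets, and $\sigma$ on all edges at positions at most $0$. Let $\A_i$ be the message formed by these observations in a subtree whose top edge is at $i$. Define $\B_j$ likewise for a top vertex at $j$. Put
\[
\bar\A_j=\frac1w\sum_{a=0}^{w-1}\A_{j-a},\qquad\bar\B_i=\frac1w\sum_{a=0}^{w-1}\B_{i+a}.
\]
Then $\B_j=\cV\bar\A_j$ for all $j$, and $\A_i=\cE\bar\B_i$ for $i\ge1$. For $i\le0$, both $\A_i$ and $\B_i$ are perfect. In particular $\cE\bar\B_i\preceq\A_i$ for all $i$.

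Shifting a subtree to the right removes observations, so $\A_{i+1}\preceq\A_i$ and $\B_{j+1}\preceq\B_j$. The laws of the posteriors decrease in convex order, and hence converge. Call the limiting messages $\A_\infty,\B_\infty$. The operators and the entropies are continuous under this convergence, because the child edges outside a large finite set carry arbitrarily little probability and entropy. So $(\A_\infty,\B_\infty)$ is a fixed point. Put $E=[\A_\infty,\B_\infty]$.

Let $\nabla\A_i=\A_i-\A_{i-1}$, and similarly for the other sequences. By \eqref{e:diff} and \eqref{e:pos},
\[
\Phi(\bar\A_j)-\Phi(\bar\A_{j-1})\ge[\nabla\bar\A_j,\B_{j-1}],\qquad
\Psi(\bar\B_i)-\Psi(\bar\B_{i-1})\ge[\A_{i-1},\nabla\bar\B_i].
\]
All these terms are nonnegative, and the entropies vanish on perfect messages. Summing over $\mathbb Z$ gives
\[
\Phi(\A_\infty)+\Psi(\B_\infty)\ge\sum_i\big([\nabla\A_i,\bar\B_{i-1}]+[\A_{i-1},\nabla\bar\B_i]\big)=E-\sum_i[\nabla\A_i,\nabla\bar\B_i],
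\]
where the equality telescopes $[\A_i,\bar\B_i]$. By \eqref{e:pos}, the last sum is at most
\[
\frac1w\sum_{i,j}[\nabla\A_i,\nabla\B_j]=\frac Ew .
\]
Since $\Psi(\B_\infty)=E/k$, we conclude that
\begin{equation}\label{e:wave}
\cS(\A_\infty,\B_\infty)\ge-kE/w .
\end{equation}

Choose $w$ so large that $(k/w)\int\E h(x)\,d\xi<|s(\beta)|$ and $k/w<\sqrt\beta/400$. By the first condition and \eqref{e:wave}, the fixed point is not trivial. By the second condition and lemma~\ref{l:gap}, $E=0$. Therefore $[\A_i,\bar\B_i]=0$ for every $i$, and the observations determine $\sigma$.

\medskip\noindent\textbf{The ring.}
Take an edge outside the seed, and lift positions to $\mathbb Z$ so that it lies in $\{1,\dots,\Gamma-w\}$. The positions of adjacent edges differ by at most $w-1$. So on every path from this edge, the first edge at a nonpositive position belongs to the seed. Given $\sigma$ on these first edges, the values behind them carry no further information, by the Markov property. Thus the seed of the ring suffices. \qed

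\subsection{From decoding to existence: lemma~\ref{l:count}}

Take $w$ from lemma~\ref{l:sat}. We will choose $\Gamma$, and then integers $T\le L_0\le L$ in this order, all independent of $N$.

\medskip\noindent\textbf{A local approximation of $x$.}
Delete all edges of cost above $L$, and round the remaining costs up to multiples of $2^{-L}$. The \emph{$L$-view} of an edge is its depth-$L$ neighborhood in what remains, with parts, positions and rounded costs. As $L$ grows, these views increase to the whole tree. Put $x'_e=\E[x_e\mid L\text{-view}]$, with $x'_e=0$ on deleted edges, and
\[
x^L_e=x'_e\Big/\max\Big\{1,\ \max_{v\in e}\sum_{g\ni v}x'_g\Big\}.
\]
Then $\sum_{e\ni v}x^L_e\le1$. Martingale convergence and $\sum_{e\ni v}x_e=1$ give $\int\E|x^L-x|\,d\xi\to0$. This has three consequences.
\begin{enumerate}
\item[(a)] $\int\E x^Ld\xi\to1$, and the rounded cost of $x^L$ is at most $u(\beta)+2^{-L}$.
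\item[(b)] Define $s_L$ as $s(\beta)$, with $x^L$ in place of $x$. Then $\liminf s_L\ge s(\beta)$. Use Fatou's lemma for $-x\ln x$, and the bound $|(1-x)\ln(1-x)|\le x$ for the other term.
\item[(c)] Define a planted matching from $x^L$ as in section~\ref{s:se}, using the probabilities $x_g^L/(1-x^L_e)$. A vertex stays unmatched with the remaining probability. On any fixed view, its law converges in total variation to that of $\sigma$.
\end{enumerate}
Also, by \eqref{e:omega}, the mean of $x^L_e$ given its position and its rounded cost $\xi$ is at most $2\beta e^{-\beta\xi}$.

\medskip\noindent\textbf{Conditioning on types.}
Truncate and round the finite coupled hypergraph in the same way, and call the result $G$. The \emph{type} $\tau$ of an edge is its depth-$(L+1)$ neighborhood in the universal cover. It determines $x^L_e$, which we write $x_\tau$. Number the incidences at each vertex at random, and call them \emph{ports}. A port has the type of its edge.

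Condition on the types of all edges and ports, and let $m_\tau$ be the number of edges of type $\tau$. Let $\cG$ be the set of all ways to attach, for each $\tau$ and each part, these $m_\tau$ edges bijectively to the $m_\tau$ ports of type $\tau$ in that part.

Every element of $\cG$ has the prescribed types. This follows by induction on depth: the depth-$d$ tree behind a port is assembled from the marks and the depth-$(d-1)$ trees recorded at the other ports of its vertex. All elements of $\cG$ are equally likely, so $G$ is uniform on $\cG$.

The empirical laws of the edge types, and of the lists of port types at vertices, converge in probability to their laws on the tree. We fix types for which this convergence holds. There are countably many possible types, and tightness gives $\sum_\tau\sqrt{m_\tau}=o(n)$.

\medskip\noindent\textbf{A planted law on $\cG$.}
Independently, mark each edge with probability $x_\tau$. Independently again, let each vertex mark at most one of its ports, choosing a port of type $\tau$ with probability $x_\tau$.

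For each $\tau$ there are $k+1$ counts of marks, one for the edges and one for each part. Each has mean $m_\tau x_\tau$ and variance at most $m_\tau$. Erase marks until all these counts equal their minimum $n_\tau$. This erases $o(n)$ marks in expectation. Call the resulting marking $X$.

Given $X$, let $G^*$ be uniform among the elements of $\cG$ that attach marked edges to marked ports. There are $|\cG|\prod_\tau\binom{m_\tau}{n_\tau}^{-k}$ of them. The marked edges form a matching of $G^*$, and together with $G^*$ they determine $X$.

Erasing $o(n)$ out of $O(n)$ possible marks changes the entropy by $o(n)$. Hence
\begin{align*}
H(X)&\ge\sum_\tau m_\tau\big(h(x_\tau)-kx_\tau\ln x_\tau\big)-o(n),\\
H(G^*\mid X)&\ge\ln|\cG|-k\sum_\tau m_\tau h(x_\tau)-o(n).
\end{align*}
Adding these gives
\begin{equation}\label{e:joint}
H(X,G^*)\ge\ln|\cG|+ns_L-o(n).
\end{equation}

\medskip\noindent\textbf{Decoding.}
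Explore $(G^*,X)$ from a uniform edge. Each step chooses a uniform unused port or edge with a given type and mark. Before the erasures, a port of type $\tau$ is marked with probability $x_\tau$, whatever the other types at its vertex. So the marks do not bias the types encountered. The local limit is therefore the coupled tree carrying the planted matching of~(c).

We bound $H(X\mid G^*)$ by revealing the marks of the edges in three groups. By concavity of $h$, the seed and the edges of cost above $T$ contribute at most
\[
n\,\frac w\Gamma\int_0^\infty h(2\beta e^{-\beta\xi})\,d\xi+n\int_T^\infty h(2\beta e^{-\beta\xi})\,d\xi+o(n).
\]
Choose $\Gamma$ and $T$ to make this less than $\eta n/8$.

There remain at most $(T+o(1))n$ edges. By lemma~\ref{l:sat} and martingale convergence, on the tree $\sigma_e$ can be guessed from the $L_0$-view and the seed values inside it. The average error probability over costs at most $T$ tends to zero as $L_0\to\infty$. By (c) and local convergence, the same rule works on $(G^*,X)$ when $L$, and then $N$, are large. Fano's inequality bounds the contribution of these edges by $\eta n/8$. Thus $H(X\mid G^*)\le\eta n/4$. By \eqref{e:joint} and (b),
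\begin{equation}\label{e:HG}
H(G^*)\ge\ln|\cG|+(s(\beta)-\eta/2)n .
\end{equation}

Let $\cG_0\subset\cG$ consist of the hypergraphs that have a matching $F$ with $\cH(F)\le(u(\beta)+\eta)n$ for the rounded costs. By (a) and the law of large numbers, $G^*\in\cG_0$ with probability $1-o(1)$ if $L$ is large. Consequently
\[
H(G^*)\le\ln2+\ln|\cG|+(1-o(1))\ln\frac{|\cG_0|}{|\cG|}.
\]
With \eqref{e:HG}, this gives $|\cG_0|/|\cG|\ge e^{(s(\beta)-3\eta/4)n}$ for large $N$.

The ratio $|\cG_0|/|\cG|$ is the conditional probability that the unplanted hypergraph $G$ lies in $\cG_0$. On that event $C_\theta\le(u(\beta)+\eta)n$, because costs were rounded up. Averaging over the types proves the lemma. \qed

\end{document}
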